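\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{introcor}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\ee}{\mathbf{e}}
\numberwithin{equation}{section}

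\begin{document}

\title[Uniform bounds for integral torsion points]{Uniform bounds for integral torsion points on abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform version of Ih's conjecture for torsion points of order prime to the characteristic, over function fields of curves in any characteristic. On a semistable abelian variety, those torsion points that are $S$-integral with respect to a non-special divisor $D$ lie on a divisor of degree at most $c\,(1+\#S)$. The constant depends only on the dimension, on $h^0(D)$ and on the genus of the curve. Linear growth in $\#S$ is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field, and let $D$ be an effective divisor with a component that is not a torsion translate of an abelian subvariety. Ih's conjecture \cite{BIR} predicts that, for each finite set $S$ of places, the torsion points that are $S$-integral with respect to $D$ fail to be Zariski dense.

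Over a function field $K/k$ there are more exceptions. An irreducible subvariety of $A_{\Kb}$ is called \emph{special} if it is the sum of a torsion point, an abelian subvariety, and the image of a constant subvariety of the $\Kb/\overline{k}$-trace. De Jong, Looper and Shokrieh proved the following.

\vspace{2mm}
\noindent\textbf{Theorem} (\cite{dJLS})\textbf{.} \emph{Let $A$ be an abelian variety over a global function field of characteristic $p$, and let $D$ be an effective divisor with a non-special component. For any finite $S$ and any model of $A$, the prime-to-$p$ torsion points that are $S$-integral with respect to $D$ lie in a proper closed subset.}
\vspace{2mm}

Their argument takes a limit along a generic net and uses a separate Tate--Voloch constant at each place of $S$. It gives no bound for the closed subset. We bound its degree, uniformly in $A$, $D$ and $p$, and optimally in $\#S$.

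\subsection{Our main result}

Let $k$ be any algebraically closed field, of characteristic $p\ge0$. Let $K$ be the function field of a smooth projective curve $C/k$ of genus $\gamma$. For an abelian variety $A/K$, write $A'_\tor\subseteq A(\Kb)$ for the torsion of order prime to $p$; this means all torsion if $p=0$. If $S$ is a finite set of places containing those of bad reduction, then $A$ extends to an abelian scheme over $C\setminus S$. Let $T(D,S)$ be the set of $x\in A'_\tor$ whose closure in this scheme is disjoint from the closure of $D$.

\begin{mainthm}
For all positive integers $g,d$ there is a constant $c=c(g,d)$ with the following property. Let $A/K$ be a semistable abelian variety of dimension $g$. Let $D$ be a geometrically integral divisor on $A$ that is not special and satisfies $h^0(A,\mathcal{O}(D))\le d$. Let $S$ be a finite set of places containing those of bad reduction. Then $T(D,S)$ lies on an effective divisor of $A_{\Kb}$ numerically equivalent to $nD$, with
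\[ n\le c\,\kappa\,(1+\gamma+\#S). \]
Here $\kappa=(1+\gamma)^{12}$ if $D_{\Kb}$ is a translate of an abelian subvariety, and $\kappa=1$ otherwise. If $D$ is ample, the places of bad reduction need not be counted in $\#S$.
\end{mainthm}

The constant does not depend on $k$, on $p$, or on the heights of $A$ and $D$. The examples in \S\ref{sec:sharp} show that the order of growth in $\#S$ is best possible. To recover the theorem of \cite{dJLS}, extend the constant field, keep one non-special component, pass to a finite extension over which that component is defined and $A$ is semistable, and enlarge $S$.

\begin{introcor}
In the setting of the Main Theorem, the following hold.
\begin{itemize}
\item[(i)] If $A$ is an elliptic curve, then $\#T(D,S)\le c\,(1+\gamma)^{12}(1+\gamma+\#S)$ with $c$ absolute.
\item[(ii)] If $p=0$ and $A$ is geometrically simple, then $\#T(D,S)$ is bounded in terms of $g$, $d$, $\gamma$ and $\#S$.
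\end{itemize}
\end{introcor}

Part (i) is the case $g=1$. Part (ii) follows from the theorem of Gao--Ge--K\"uhne \cite{GGK}: in characteristic zero, the torsion points of a subvariety $X$ are covered by cosets contained in $X$, whose number is bounded in terms of $g$ and $\deg X$.

The closest earlier quantitative result is due to Petsche \cite{Pe}. For a point $P$ of positive height on an elliptic curve, he bounds the number of $S$-integral torsion points, of any order, by
\[ \hat h(P)^{-2}\Big(\tfrac1{12}\#S\cdot \hgt(j)+\sum_{v\in S}m_v(P)\Big)^2, \]
where $m_v(P)$ measures how close $P$ is to torsion at $v$.

\subsection{Ingredients of the proof}

Let $\theta$ be a section with divisor $D$. We attach to it two heights $m\le h$, defined by Mahler measures and by supremum norms respectively. We construct the required divisor directly, as the divisor of a section of negative height. This is in the spirit of Fekete's theorem in capacity theory, and the degree that it gives involves the ratio $h/m$.

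Bounding $h/m$ is an instance of the ``new gap principle'' of \cite{GGK}. Lin--Lu--Yap \cite{LLY} have recently established such height gaps in all characteristics, and we do not claim the principle as new. We include a short proof of the version that we need. It compares two equidistribution statements, following the idea of Ullmo and Zhang \cite{Zh98} and its tropical form due to Gubler \cite{Gu07}. For elliptic curves we use the method of Hindry--Silverman \cite{HS}.

\subsection{A Tate--Voloch type result}

The main input to the construction is Theorem~\ref{thm:prox}. It says that a torsion point which is very close to $D$ at some place is also close to a second divisor, independent of the point and of the place. The constants are controlled at all places at once. Where \cite{dJLS} uses a local Frobenius element, we use a derivation of $K$. The use of jets to study torsion and to bound intersection multiplicities goes back to Manin \cite{Ma}, Voloch \cite{Vo}, Buium \cite{Bu92,Bu94}, Buium--Voloch \cite{BV} and Hrushovski \cite{Hr}. To obtain uniformity, we first descend $(A,D)$ along Frobenius until one derivative suffices. We then work with elements of bounded relative height in an ultraproduct, a device from the theory of globally valued fields of Ben Yaacov and Hrushovski (cf.\ \cite{Hu}).

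\subsection{What remains open}

As in \cite{dJLS}, torsion points of order divisible by $p$ are not treated. We do not compute $c(g,d)$, and we do not know whether the factor $\kappa$ is needed. The method does not apply to number fields, where the archimedean places remain the obstacle; see \cite{dJLaS}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes notation. Part~\ref{part1} compares $h$ and $m$. Part~\ref{part2} contains the descent, the Tate--Voloch type result, the auxiliary section and the proof of the Main Theorem.

\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, implied constants and the positive constants $c,c_1,c_2,\dots$ depend only on $g$ and $d$. Stabilizers are taken in the sense of schemes. An integral divisor with trivial stabilizer is ample \cite[\S6]{Mu}, and no nonzero invariant vector field is tangent to it. If $A$ is semistable, then $K(A'_\tor)/K$ is unramified at the good places and tamely ramified at the bad ones \cite[Exp.~IX]{SGA7}.

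\subsection{Places and degrees}

The letter $w$ denotes a valuation of $\Kb$ extending $\ord_v$ for some place $v$ of $K$. We put $|a|_w=\exp(-w(a))$ and write $\mathbb{C}_w$ for the completion. Let $dw$ be the measure for which the valuations above a place $u\mid v$ of a finite extension $K'$ have mass $[K'_u:K_v]/[K':K]$. The product formula holds, and $\hgt(a)=\int\log^+|a|_w\,dw$ is the Weil height. A \emph{weight} is a real function of $w$ that comes from a finitely supported function on the places of a finite extension.

A \emph{normed space} is a finite-dimensional $\Kb$-vector space $V$ with an ultrametric norm on each $V\otimes\mathbb{C}_w$. We require that the family be Galois invariant over some finite extension of $K$, and that some basis be orthonormal above almost all $v$. Put $h(s)=\int\log\|s\|_w\,dw$ for $s\ne0$, and let $\deg V$ be minus the height of a generator of $\det V$. We use three standard facts.
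\begin{itemize}
\item[(D1)] The degree is additive in exact sequences with the induced norms, and does not decrease when the norms decrease. For any basis $(s_i)$ one has $\deg V\ge-\sum h(s_i)$.
\item[(D2)] If $\deg V>0$, then $h(s)<0$ for some $s\ne0$.
\item[(D3)] If a weight has integral zero, it is an $L^1$-limit of weights $\log|a|_w$ with $a\in\Kb^\times$.
\end{itemize}
For (D2), approximate the norms by those of a vector bundle of positive degree on a finite cover of $C$. Its dual is not nef, so on a further cover it has a line subbundle of positive degree. For (D3), approximate the weight by a $\mathbb{Q}$-divisor of degree zero, apply Riemann--Roch to a large multiple, and extract a root.

\subsection{Canonical metrics}

Every rigidified line bundle on $A_{\Kb}$ carries canonical metrics $\|\cdot\|_w$, compatible with tensor products and homomorphisms \cite[\S3]{Gu10}. Translation by a torsion point preserves them up to a weight of integral zero. For a section $s$ and a torsion point $x$ with $s(x)\neq0$, the vanishing of the N\'eron--Tate height reads
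\begin{equation}\label{eq:prod}
\int\log\|s(x)\|_w\,dw=0 .
\end{equation}
We give spaces of sections the supremum norms, written $\|s\|_w$. Since torsion is Zariski dense, \eqref{eq:prod} gives $h(s)\ge0$ for all $s\ne0$. By (D2), every line bundle $N$ satisfies
\begin{equation}\label{eq:degneg}
\deg H^0(A_{\Kb},N)\le0 .
\end{equation}

Let $\varSigma_v$ be the canonical skeleton of $A$ at $v$, and $\mu_v$ its Haar probability measure. The \emph{Mahler measure} of $s\ne0$ is
\[ m(s)=\iint\log\|s(y)\|_w\,d\mu_v(y)\,dw . \]
Both $h(s)$ and $m(s)$ depend only on the divisor of $s$. Both are invariant under pullback by isogenies and by torsion translations, and $m$ is additive.

We use adelic intersection theory as in \cite{Zh95,Gu07,Gu08}. Let $\overline{N}$ be an ample $\mathbb{Q}$-line bundle with a semipositive adelic metric, and $X$ an integral subvariety of dimension $r$. Zhang's inequalities for the essential minimum of the height on $X$ state that
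\begin{equation}\label{eq:zhang}
\frac{\overline{N}^{r+1}\cdot X}{(r+1)\,N^r\cdot X}\le\ess_{\overline{N}}(X)\le\frac{\overline{N}^{r+1}\cdot X}{N^r\cdot X},
\end{equation}
where the second requires all points to have nonnegative height.

Let $D$ be a geometrically integral ample divisor, $L=\mathcal{O}(D)$, and $\theta$ the canonical section. Put $\Lb_0=\frac12(\Lb+[-1]^*\Lb)$, and let $q\ge0$ be its N\'eron--Tate height. We have $\Lb_0^g\cdot\Lb=0$, so the induction formula of \cite[Th\'eor\`eme~4.1]{CLT} gives $m(\theta)=(\Lb_0^g\cdot D)/L^g$; cf.\ \cite[\S10]{dJLS}. In particular
\begin{equation}\label{eq:ess}
0\le m(\theta)/g\le\ess_{\Lb_0}(D)\le m(\theta).
\end{equation}
Special subvarieties have essential minimum zero. Conversely, Yamaki \cite[Theorem~1.4]{Ya} proved that an integral divisor of essential minimum zero is special.

\begin{definition}
A pair $(A,D)$ over $K$ is \emph{admissible} if $A$ is semistable of dimension $g$, and $D$ is a geometrically integral divisor with trivial stabilizer, with $h^0(L)\le d$ and $m(\theta)>0$. We then write $h=h(\theta)$ and $m=m(\theta)$.
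\end{definition}

All pairs in \S\S\ref{sec:skeleton}--\ref{sec:aux} are admissible.

\part{Heights of divisors over function fields}\label{part1}

We first describe norms of sections on the skeleton. We then show that $h$ and $m$ have the same order of magnitude.

\section{Theta functions on the skeleton}\label{sec:skeleton}

Since $k$ is algebraically closed, the Raynaud uniformization of $A$ is split over $K_v$. Thus $\varSigma_v=\mathbb{R}^t/\Lambda$ with $t\le g$, and each $w\mid v$ gives a retraction $\tau_w$ onto $\varSigma_v$, which is a homomorphism on $A(\Kb)$. The polarization $L$ defines a Euclidean inner product on $\mathbb{R}^t$ that is integral on $\Lambda$. Let $R_v$ be the diameter of $\varSigma_v$. Then $R_v=0$ at good places and $R_v\ge1/2$ at bad places. Put
\[ \delta=\sum_vR_v^2 . \]

Let $N$ be numerically equivalent to $L^n$, with $n\ge1$. The Fourier expansion of theta functions \cite{BL,FRSS} gives the following. There are a finite set $Q\subset\varSigma_v$, stable under translation by $\varSigma_v[n]$, and a decomposition $H^0(N)\otimes\mathbb{C}_w=\bigoplus_{u\in Q}H_u$ into spaces of equal dimension, such that for $s=\sum s_u$ and $y\in\varSigma_v$,
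\begin{equation}\label{eq:fourier}
\log\|s(y)\|_w=\max_{u\in Q}\Big(\log\|s_u\|_w-\frac n2\dist(y,u)^2\Big).
\end{equation}
Moreover, supremum norms are attained on $\varSigma_v$. Here $H_u$ collects the Fourier terms in one class of the character lattice modulo the image of $\Lambda$ under the polarization $N$. The canonical norm of each term is a Gaussian on $\mathbb{R}^t$, and $Q$ is the set of their centres modulo $\Lambda$.

Let $\psi_v$ be the function $\log\|\theta(y)\|_w$ on $\varSigma_v$, which does not depend on $w\mid v$, and let $\overline\psi_v$ be its mean. By \eqref{eq:fourier} it is $R_v$-Lipschitz.

\begin{lem}\label{lem:szego}
Let $V=H^0(A_{\Kb},N)$ with $N$ as above, and let $j\ge1$. For the supremum norms,
\[ \deg(\theta^jV)=\deg V-\big(jm+O(j^2\delta/n)\big)\dim V . \]
\end{lem}
\begin{proof}
By \eqref{eq:fourier} we have $\log\|\theta^js\|_w=\max_u(\log\|s_u\|_w+\psi^*(u))$, where
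\[ \psi^*(u)=\max_y\Big(j\psi_v(y)-\frac n2\dist(y,u)^2\Big). \]
So the logarithm of the norm on $\det V$ increases by $\dim V$ times the average of $\psi^*$ over $Q$. The Lipschitz bound gives $0\le\psi^*-j\psi_v\le j^2R_v^2/(2n)$. The Voronoi cells of a coset of $\varSigma_v[n]$ have radius $R_v/n$, so the average of $\psi_v$ over $Q$ is within $R_v^2/n$ of $\overline\psi_v$. Now integrate over $w$.
\end{proof}

We view a character $\chi\colon\varSigma_v\to\mathbb{R}/\mathbb{Z}$ as an element of the dual lattice, of length $|\chi|$. Put $\ee(z)=\exp(2\pi iz)$.

\begin{lem}\label{lem:char}
At each bad place there is a character $\chi_v$ with $|\chi_v|\asymp R_v^{-1}$ whose Fourier coefficient satisfies $|\widehat\psi_v(\chi_v)|\gg R_v^2$.
\end{lem}
\begin{proof}
Drop the index $v$. For $N=L$ we have $\#Q\le d$. Hence \eqref{eq:fourier} gives a $\Lambda$-periodic tiling of $\mathbb{R}^t$ by convex polytopes, in at most $d$ classes, on each of which $\psi$ is a quadratic polynomial with Hessian $-I$. One tile $P$ has measure at least $1/d$ in $\varSigma$. A ball of radius $\eta R$ in $\varSigma$ has measure at most $2\eta$, as one sees by placing disjoint balls along a minimizing geodesic of length $R$. So $P$ has diameter at least $R/(2d)$.

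A second difference along a diameter gives $\sup_P|\psi-\overline\psi|\gg R^2$. For quadratic polynomials on a convex body, the supremum norm and the normalized $L^2$-norm are comparable, with constants depending only on the dimension; this follows from John's ellipsoid theorem. Therefore
\[ \sum_{\chi\ne0}|\widehat\psi(\chi)|^2\gg R^4, \qquad\text{while}\qquad \sum_\chi 4\pi^2|\chi|^2|\widehat\psi(\chi)|^2\le R^2 \]
by the Lipschitz bound. So at least half of the first sum comes from $|\chi|\le c/R$. A nonzero character takes the value $1/2$, and hence has length at least $1/(2R)$. Thus only $O(1)$ characters satisfy $|\chi|\le c/R$, and one of them is as required.
\end{proof}

\begin{cor}\label{cor:hm}
We have $h-m\asymp\delta$ and $h\gg1$. The number of bad places is $O(h)$.
\end{cor}
\begin{proof}
We have $|\widehat\psi_v(\chi_v)|\le\int(\max\psi_v-\psi_v)\,d\mu_v\le R_v^2$, and the middle terms sum to $h-m$. Each bad place contributes at least $1/4$ to $\delta$. If there is no bad place, the canonical metric comes from a line bundle on an abelian scheme over $C$, and $h=m$ is a positive integer.
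\end{proof}

\section{A height gap for divisors}

\subsection{The case of dimension at least two}

\begin{thm}\label{thm:gap}
If $g\ge2$, then $h\ll m$.
\end{thm}
\begin{proof}
By Corollary~\ref{cor:hm} we must show $\delta\ll m$, and we may assume $\delta>0$. At the bad places consider functions
\[ f_v=\epsilon R_v^2\operatorname{Re}\big(\zeta_v\,\ee(\chi_v)\big),\qquad 0<\epsilon<1,\quad \zeta_v\in\mathbb{C},\quad|\zeta_v|\le1 . \]
They have mean zero and Hessian $O(\epsilon)$. Let $\Lb_f$ be obtained from $\Lb_0$ by multiplying the metric by $\exp(-f_v\circ\tau_w)$. Its height function is
\[ q_f(x)=q(x)+\epsilon\sum_vR_v^2\operatorname{Re}(\zeta_vz_v(x)),\qquad z_v(x)=\int_{w\mid v}\ee(\chi_v(\tau_wx))\,dw . \]
For small $\epsilon$ the function $|y|^2/2+f_v(y)$ is convex. The metric is then semipositive, with Monge--Amp\`ere measure $L^g\cdot\det(I+\Hess f_v)\,\mu_v$; see \cite[Theorems~4.10 and~6.2]{GS} and \cite[\S8]{BGJK}.

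For $0\le t\le1$ we have $\sum_v\int f_v\det(I+t\Hess f_v)\,d\mu_v=O(\epsilon^2\delta)$. Differentiating $\Lb_{tf}^{g+1}$ in $t$ shows that $\Lb_f^{g+1}=O(\epsilon^2\delta)$, and it follows that $\Lb_f^g\cdot\Lb_0=O(\epsilon^2\delta)$. The bundle $\Lb-\Lb_0$ is odd, so the Chambert-Loir measures involving it vanish \cite[\S3]{Gu10}. Hence $\Lb_f^g\cdot(\Lb-\Lb_0)=\Lb_0^g\cdot(\Lb-\Lb_0)=0$. The induction formula now gives
\[ \frac{\Lb_f^g\cdot D}{L^g}=\sum_v\int\psi_v\det(I+\Hess f_v)\,d\mu_v+O(\epsilon^2\delta)=m+\sum_v\int\psi_v\,\Delta f_v\,d\mu_v+O(\epsilon^2\delta). \]
In the last step we used that the determinant has mean $1$ and that $|\psi_v-\overline\psi_v|\le R_v^2$. By \eqref{eq:zhang},
\begin{equation}\label{eq:two}
\ess_{\Lb_f}(A)\ge-c\epsilon^2\delta,\qquad g\ess_{\Lb_f}(D)\ge\sum_v\int\psi_v\,\Delta f_v\,d\mu_v-c\epsilon^2\delta .
\end{equation}

By Lemma~\ref{lem:char} we can choose the $\zeta_v$ so that the last sum is $\gg\epsilon\delta$. For a suitable fixed $\epsilon$ we get $\ess_{\Lb_f}(D)>2c_1\delta$. Suppose that $m<\eta\delta$ with $\eta<c_1$. By \eqref{eq:ess} there is a Zariski dense set $\Xi\subseteq D(\Kb)$ on which $q<\eta\delta$ and $q_f>2c_1\delta$. On this set $\sum_vR_v^2|z_v(x)|\ge c_1\delta$.

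Since $D$ is irreducible and $|z_v(x)|\le1$, we may shrink $\Xi$, keeping it dense, so that each $z_v(x)$ varies by less than $\eta$ on $\Xi$. Let $z_v$ be the values at one point of $\Xi$. By convexity, $\sum_vR_v^2|z_v|^4\ge c_1^4\delta$.

Now choose a new $f$, with $\zeta_v=-\overline{z}_v^{\,2}$ and a new small $\epsilon$. By \eqref{eq:two} there is a proper closed $K$-subset $Z\subset A$ outside which $q_f\ge-(c\epsilon^2+\eta)\delta$. We have $D+D=A$, because $D$ has positive dimension and trivial stabilizer. So there is $y\in\Xi$ with $D+y\not\subseteq Z$. The same holds for the finitely many conjugates $\sigma y$, and thus there is $x\in\Xi$ with $x+\sigma y\notin Z$ for all $\sigma$.

We have $q(x+\sigma y)\le4\eta\delta$, and the average of $z_v(x+\sigma y)$ over the conjugates is $z_v(x)z_v(y)$. Averaging $q_f(x+\sigma y)$ and dividing by $\delta$ gives
\[ -c\epsilon^2-\eta\le4\eta-\epsilon c_1^4+2\epsilon\eta . \]
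For a fixed small $\epsilon\le c_1^4/(2c)$ this forces $\eta\gg1$.
\end{proof}

\subsection{The case of elliptic curves}

\begin{prop}\label{prop:ell}
Let $g=1$. If $p>0$, assume that $(A,D)$ has no model over $K^p$. Then $h\ll(1+\gamma)^6m$.
\end{prop}
\begin{proof}
Here $D$ is a point $P\in A(K)$ and $m=q(P)$. We may assume that the number $s$ of bad places is positive. At these places put $N_v=-\ord_vj(A)=4R_v^2$, and let $N=\sum N_v=4\delta$. The Hodge bundle $\omega$ has degree $N/12$. Let $\Omega$ be the sheaf of differentials on $C$ with logarithmic poles at the bad places.

If $dj(A)\ne0$, the Kodaira--Spencer map $\omega^2\to\Omega$ is nonzero. Otherwise $p>0$ and $A$ has a model $A_1$ over $K^p$, since $j(A)\in K^p$ and quadratic twists descend. By assumption $P\notin A_1(K^p)$. So pulling back invariant differentials of $A_1$ along $P$ gives a nonzero map to $\Omega_{K/K^p}=\Omega_{K/k}$. It is regular at good places, and at bad places it sends a generator of $\omega$ to $du/u$, where $u$ is a Tate parameter of $P$. Thus we get a nonzero map $\omega\to\Omega$. In both cases $N\le12(2\gamma-2+s)$, so $\sigma=N/s\ll1+\gamma$.

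By Tate's formula for local heights, $q(aP)\ge\frac12\sum_vN_vB_2(a\alpha_v)$ for $a\ne0$. Here $\alpha_v\in N_v^{-1}\mathbb{Z}$ and $B_2(z)=\sum_{l\ne0}\ee(lz)/(2\pi^2l^2)$. Keeping only the frequencies divisible by $N_v$ gives
\[ \sum_{1\le a,b\le J}B_2((a-b)\alpha_v)\ge\frac{J^2}{6N_v^2}. \]
The diagonal terms contribute $J/6$, and $\sum N_v^{-1}\ge N/\sigma^2$. Hence
\[ J^4m\ge\sum_{a\ne b}q((a-b)P)\ge\frac{JN}{12}\Big(\frac{J}{\sigma^2}-1\Big). \]
Taking $J=\lceil2\sigma^2\rceil$ gives $\delta\ll\sigma^6m$.
\end{proof}

\part{A uniform version of Ih's conjecture}\label{part2}

We reduce to pairs that admit no further descent along Frobenius, and prove the Tate--Voloch type result for those. Together with Part~\ref{part1}, it yields the auxiliary section.

\section{Descent along Frobenius}\label{sec:descent}

In this section $p>0$. Let $K_s$ be the separable closure of $K$, and let $\partial=d/dt$ for a separating element $t$. Then $\partial^p=0$, and the constants of $\partial$ in $K$ form the field $K^p$.

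We recall Cartier descent. Models over $K^p$ of a $K$-scheme correspond to lifts of $\partial$ to the structure sheaf with vanishing $p$-th power. A closed subscheme descends if and only if its ideal is stable under the lift. On an abelian variety, a vector field vanishing at the origin is zero. So a lift of $\partial$ that preserves the origin is unique, and its $p$-th power vanishes. The same statements hold over $K_s$.

Define $\phi\colon A^\flat\to A$ to be the identity if $A$ has a model over $K^p$, and the Verschiebung $A^{(p)}\to A$ otherwise. In both cases $A^\flat$ has a model over $K^p$. Also $d\phi\ne0$, for if the Verschiebung has zero differential then $A\cong A^{(p^2)}$. A nonzero vector in the image of $d\phi$ is not tangent to $D$. Hence $\phi^*D$ is geometrically reduced, and its geometric components are defined over $K_s$.

\begin{definition}
The pair $(A,D)$ is \emph{minimal} if no geometric component of $\phi^*D$ is defined over $K_s^p$. In characteristic zero, every admissible pair is called minimal.
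\end{definition}

A minimal pair has no model over $K^p$. Minimality is unaffected by finite separable extensions.

\begin{prop}\label{prop:descent}
There are an integer $a\ge0$, a minimal admissible pair $(A_1,D_1)$ over $K^{p^a}$, and an isogeny $\pi\colon A_{1,K}\to A$ of $p$-power degree such that $\pi_*D_1=D$.
\end{prop}
\begin{proof}
Suppose that $(A,D)$ is not minimal. Let $D''$ be the sum of those components of $\phi^*D$ that are defined over $K_s^p$. It is Galois stable, so both $D''$ and its stabilizer $H$ are defined over $K^p$. The scheme-theoretic image of $D''$ is $D$, so $H\subseteq\ker\phi$.

We claim that $H(\Kb)$ permutes the components of $D''$ transitively. Write two of them as $D'$ and $D'+\tau$, with $\tau\in(\ker\phi)(\Kb)$. All components of $\phi^*D$ are translates of $D'$, so they have a common stabilizer $H'$, which is defined over $K_s^p$. In $A^\flat/H'$, the transporter from $D'/H'$ to $(D'+\tau)/H'$ is a torsor under the trivial group. So the image of $\tau$ is $K_s^p$-rational. Translation by $\tau$ therefore preserves the set of components defined over $K_s^p$, which proves the claim.

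Put $A_1=A^\flat/H$ and $D_1=D''/H$, and let $\pi\colon A_{1,K}\to A$ be induced by $\phi$. Then $A_1$ is semistable over $K^p$, and $D_1$ is geometrically integral with trivial stabilizer. The identity component of $\ker\pi$ stabilizes the reduced divisor $\pi^*D$, hence also its component $D_1$. So $\pi$ is \'etale, and $\pi^*D$ is the sum of $\deg\pi$ distinct torsion translates of $D_1$. It follows that
\[ \pi_*D_1=D,\qquad h^0(D_1)=\frac{h^0(D)}{(\deg\pi)^{g-1}}\le d,\qquad m_1=\frac{m}{p\deg\pi}, \]
where $m_1$ is computed over $K^p$. In particular $(A_1,D_1)$ is admissible.

We repeat this step as long as the pair is not minimal. The fields that occur all have genus $\gamma$. If the process did not stop, $m$ would tend to zero. For $g\ge2$ this contradicts $m\gg h\gg1$. For $g=1$, Proposition~\ref{prop:ell} shows that from some point on each pair has a model over the next field. Each step then has $\pi=\mathrm{id}$ and divides $h$ by $p$, which contradicts $h\gg1$.
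\end{proof}

\section{Ultraproducts and bounded heights}\label{sec:ultra}

The characteristic is again arbitrary. Let $\|\cdot\|_w^\circ$ be the metric on $L$, and on its powers, rescaled so that the supremum norm $\|\theta\|_w^\circ$ equals $1$.

Consider a sequence of admissible pairs $(A_i,D_i)$ over function fields $K_i$, with the same $g$ and the same value of $h^0(D_i)$. The constant fields and the characteristics may vary. Fix real numbers $H_i\ge1+h_i$ and a non-principal ultrafilter. Statements about ``almost all $i$'' refer to this ultrafilter, and the constant in $O(H_i)$ is only required to be independent of $i$.

Let $\bK\subseteq\mathbf{\Omega}$ be the ultraproducts of the $K_i$ and of the $\Kb_i$. The elements $(a_i)$ with $\hgt(a_i)=O(H_i)$ form an algebraically closed subfield $F\subseteq\mathbf{\Omega}$. The bundles $L_i^3$ give projective embeddings with fixed Hilbert polynomials, so the sequence defines a pair $(\bA,\bD)$ over $\bK$. By \L o\'s's theorem, $\bD$ is geometrically integral with trivial stabilizer.

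\begin{lem}\label{lem:model}
The pair $(\bA,\bD)_{\mathbf{\Omega}}$ has a model over $F$. Every $F$-rational section $s=(s_i)$ of $\mathcal{O}(e\bD)$ satisfies $\int\log^+\|s_i\|_w^\circ\,dw=O(H_i)$.
\end{lem}
\begin{proof}
Consider the sections $\theta(z+a)\theta(z+a')\theta(z-a-a')$ of $\mathcal{O}(3\bD)$. They have no common zero. Since the stabilizer is trivial, translates of $\bD$ separate points and tangent vectors. So these sections define a closed immersion, as in the proof of Lefschetz's theorem \cite[\S17]{Mu}. By Zariski density, finitely many of them with $a,a'$ torsion suffice, say $X_0=\theta^3,X_1,\dots,X_l$. By (D3) we can scale $X_1,\dots,X_l$ so that $\int\log^+\|X_{j,i}\|_w^\circ\,dw\le1$.

By \eqref{eq:prod}, the image in $\mathbb{P}^l$ of a torsion point $x$ of $A_i$ has height
\[ \int\log\max_j\|X_{j,i}(x)\|_w\,dw\le3h_i+l . \]
So the torsion points of $\bA$ map into $\mathbb{P}^l(F)$. As they are dense, the image of $\bA$ is defined over $F$. So are its origin, hence its group law, and the reduced hyperplane section $\bD$.

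Finally, $s^3$ satisfies a monic equation whose coefficients are homogeneous polynomials over $F$ in the $X_j$. This gives the norm bound.
\end{proof}

\begin{cor}\label{cor:slope}
Let $(A,D)$ be admissible, let $N\ge1$ be invertible in $k$, and put $V=H^0(A_{\Kb},[N]^*L)$. Then $\deg V\ge-c\,h\dim V$.
\end{cor}
\begin{proof}
First, $H^0(L)$ has a basis of sections of height $O(h)$. Otherwise we could apply Lemma~\ref{lem:model}, with $H_i=1+h_i\ll h_i$, to a sequence along which the best constant tends to infinity. Next,
\[ V=\bigoplus_{P\in\mathrm{Pic}^0(A)[N]}[N]^*H^0(L\otimes P), \]
and each $L\otimes P$ is a translate of $L$ by a torsion point. So $V$ also has a basis of height $O(h)$. Apply (D1).
\end{proof}

Now assume that $H_i=1+\gamma_i+h_i$, and that $A_i[\ell]$ is $K_i$-rational for a fixed $\ell\in\{3,4\}$ invertible in each $K_i$. By Riemann--Roch there is a separating element $t_i\in K_i$ of degree at most $2\gamma_i+1$. The derivations $d/dt_i$ define a derivation $\partial$ of $\bK$. The weight $\epsilon_w=\max(0,\ord_v dt_i)$ has integral $O(1+\gamma_i)$. Expanding in a root of a uniformizer shows that
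\begin{equation}\label{eq:tame}
|\partial u|_w\le\exp(1+\epsilon_w)\,|u|_w
\end{equation}
for all $u$ in a tamely ramified extension of $K_i$.

\begin{lem}\label{lem:F0}
The field $F_0=F\cap\bK$ is stable under $\partial$, and $(\bA,\bD)$ has a model over $F_0$ inducing the model over $F$.
\end{lem}
\begin{proof}
Comparing poles gives $\hgt(\partial u)\le2\hgt(u)+\int\epsilon_w\,dw$ for $u\in K_i$. This proves the first assertion. Abelian varieties with an ample effective divisor and a level-$\ell$ structure have a fine moduli scheme, obtained from a relative Hilbert scheme over the moduli scheme of \cite[Ch.~7]{GIT}. Our moduli point is rational over $\bK$, and over $F$ by Lemma~\ref{lem:model}. So it is rational over $F_0$.
\end{proof}

\section{A uniform Tate--Voloch type result}

\begin{thm}\label{thm:prox}
There is $c=c(g,d)$ such that for every minimal pair $(A,D)$ there exist
\begin{itemize}
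\item an integer $1\le e\le c$ and a section $b\in H^0(A_{\Kb},L^{e+1})$ that does not vanish identically on $D$,
\item a weight $M_w\ge0$ with $\int M_w\,dw\le c\,(1+\gamma+h)$,
\end{itemize}
such that for all $w$ and all $x\in A'_\tor$,
\[ \|b\|_w^\circ\le\exp(M_w),\qquad\|b(x)\|_w^\circ\le\exp(c+M_w)\,\|\theta(x)\|_w^\circ . \]
\end{thm}

We may replace $K$ by $K(A[\ell])$, where $\ell\in\{3,4\}$ is invertible in $k$. Indeed, this extension has bounded degree and is tame, so its genus is $O(1+\gamma+h)$ by Riemann--Hurwitz and Corollary~\ref{cor:hm}. Suppose that the theorem is false. Choose minimal pairs $(A_i,D_i)$ such that the conclusion fails for the $i$-th pair with $c=i$. After passing to a subsequence we are in the setting of Lemma~\ref{lem:F0}. It suffices to prove the conclusion for almost all $i$, with a constant independent of $i$.

For a variety $X$ over a differential field, let $J_rX$ be its $r$-th jet space. If $X$ is affine with equations $f=0$, then $J_rX$ has equations $f=\partial f=\dots=\partial^rf=0$, and a point $x$ has the jet $\nabla_rx=(x,\partial x,\dots,\partial^rx)$. In positive characteristic we use only $r<p$. The space $J_rA$ is a commutative extension of $A$ by a vector group, and $\nabla_r$ is a homomorphism.

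\begin{prop}\label{prop:jets}
There are $r\ge1$ and a closed subvariety $G\subseteq J_r\bA$, defined over $F$, such that:
\begin{itemize}
\item[(a)] for almost all $i$, we have $\nabla_rx\in G_i$ for every $x\in (A_i)'_\tor$;
\item[(b)] the image of $G\cap J_r\bD$ is not Zariski dense in $\bD$.
\end{itemize}
\end{prop}

\subsection{The case where $\bK$ has positive characteristic}

Take $r=1$. The lift of $\partial$ to $\bA^\flat$ is a section of $J_1\bA^\flat\to\bA^\flat$. Let $G$ be the image of the composite
\[ \bA^\flat\longrightarrow J_1\bA^\flat\xrightarrow{\,J_1\phi\,}J_1\bA . \]
It is closed and defined over $F_0$. Each $x\in(A_i)'_\tor$ equals $\phi(y)$ for a torsion point $y$ of order prime to $p$. Such a $y$ is rational over $(K_i)_s^p$, so its jet lies on the section. This gives (a).

If $f$ is a local equation of $D_i$, the preimage of $J_1D_i$ in $A_i^\flat$ is given by $\phi^*f=\partial(\phi^*f)=0$. Suppose that it contains a component of $\phi^*D_i$. Since $\phi^*D_i$ is reduced, the ideal of that component is then stable under $\partial$. This contradicts minimality, and (b) follows. \qed

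\subsection{The case where $\bK$ has characteristic zero}

This case includes sequences whose characteristics $p_i$ tend to infinity. For an abelian variety $B$ over a differentially closed field of characteristic zero, let $B^\sharp$ be the Kolchin closure of its torsion. We use two known results.

\begin{itemize}
\item[(BH)] (Buium \cite{Bu92}, Hrushovski \cite{Hr}; see also \cite{Pi}.) Let $X\subseteq B$ be an irreducible subvariety with trivial stabilizer, such that $X-X$ generates $B$. If $X\cap B^\sharp$ is Zariski dense in $X$, then $B$ has a model over the constants.
\item[(MV)] (Manin \cite{Ma}, Voloch \cite{Vo}.) An elliptic curve $E$ with $\partial j(E)\ne0$ has a Manin homomorphism $\mathcal{M}\colon E\to\mathbb{G}_a$, given by a universal differential expression of order two. Suppose that $E$ is semistable over $K$, and that $P\in E(K)$ has $\mathcal{M}(P)=0$. If $p=0$, then $P$ is torsion. If $p$ is larger than an absolute constant, then $P\in pE(K_s)$.
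\end{itemize}

We recall the reason for the last assertion. At a place of bad reduction, let $q_v$ and $u$ be Tate parameters of $E$ and $P$, and write $du/u=\beta\,dq_v/q_v$. Then $\mathcal{M}(P)$ is a nonzero multiple of $\partial\beta$. If it vanishes, then $\beta$ is a $p$-th power, and the Cartier operator gives $\beta\in\mathbb{F}_p$. So $P\in pE(K_v)$, and $K_v/K$ is separable.

Let $G_r$ be the Zariski closure of $\nabla_r(\bA_\tor)$ in $J_r\bA$. It is a subgroup, defined over $F_0$, that maps onto $\bA$. So it is the kernel of a homomorphism from $J_r\bA$ to a vector group. For almost all $i$ this gives a homomorphism from $J_rA_i$ to a vector group, which kills all torsion of order prime to $p_i$. Thus every $G_r$ satisfies (a).

Suppose that (b) fails for every $G_r$, and work over a differential closure of $F_0$. On an affine chart, the ideals of the $G_r\cap J_r\bD$ together generate a differential ideal with zero set $\bD\cap\bA^\sharp$. By the differential Nullstellensatz, a regular function vanishing on this set vanishes on some $G_r\cap J_r\bD$. Therefore $\bD\cap\bA^\sharp$ is Zariski dense in $\bD$.

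Assume first that $\bA$ has a model over the constants. Then $\bA^\sharp$ consists of constant points, so $\bD$ is also defined over the constants. Hence $\partial$ has a lift to $\mathcal{O}_{\bA}$ preserving the origin and $\bD$. These are linear conditions, so such a lift exists over $F_0$, and thus on $(A_i,D_i)$ for almost all $i$. If $p_i>0$, the pair has a model over $K_i^{p_i}$, contrary to minimality. If $p_i=0$, its moduli point has derivative zero. The pair is then constant, contrary to $m_i>0$.

By (BH), the only remaining case is $g=1$ with $\partial j(\bA)\ne0$. Then $\bD$ is a point of $\bA^\sharp$. As $\mathcal{M}$ vanishes on torsion, it vanishes on $\bA^\sharp$. So $D_i=\{P_i\}$ with $\mathcal{M}(P_i)=0$ for almost all $i$, and we apply (MV). If $p_i=0$, then $P_i$ is torsion, contrary to $m_i>0$. If $p_i>0$, then $P_i=p_iQ_i$ with $Q_i$ separable. The Frobenius image of $Q_i$ is a component of $\phi^*D_i$ defined over $(K_i)_s^{p_i}$, contrary to minimality. This proves Proposition~\ref{prop:jets}. \qed

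\subsection{Proof of Theorem~\ref{thm:prox}}

Let $Y_0,\dots,Y_l$ be an $F_0$-basis of $H^0(\mathcal{O}(3\bD))$. On the chart $Y_j\ne0$, the ideal of $\bD$ is generated by the functions $f=\theta s/Y_j^2$, where $s$ runs through an $F_0$-basis of $H^0(\mathcal{O}(5\bD))$.

By (b), for some $a\ge2$ there is an $F$-rational section $b$ of $\mathcal{O}(3a\bD)$ that vanishes on the image of $G\cap J_r\bD$ but not on $\bD$. After replacing $b$ by a power, the Nullstellensatz gives, over each chart, an identity of functions on $G$ of the form
\[ b/Y_j^a=\sum_f\sum_{\nu=0}^rP_{f,\nu}\cdot\partial^\nu f . \]
Here the $P_{f,\nu}$ are polynomials over $F$ in the affine coordinates and their first $r$ derivatives. These identities hold on $G_i$ for almost all $i$. We fix such an $i$ and omit it from the notation.

Let $x\in A'_\tor$, let $w$ be any valuation, and choose $j$ with $\|Y_j(x)\|_w$ maximal. The affine coordinates of $x$ then have absolute value at most $1$. By (a) we may evaluate the identity at $\nabla_rx$. Since $K(x)/K$ is tame, \eqref{eq:tame} applies to the coordinates and to each $f(x)$. We obtain
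\[ |(b/Y_j^a)(x)|_w\le\exp(c'+M'_w)\max_f|f(x)|_w . \]
Here $c'$ is independent of $i$, $w$ and $x$. The weight $M'_w\ge0$ accounts for $\epsilon_w$ and for the coefficients of the $P_{f,\nu}$, so its integral is $O(H_i)$. Multiplying by $\|Y_j^a(x)\|_w^\circ$ gives
\[ \|b(x)\|_w^\circ\le\exp(c'+M'_w)\,\max_{s,j}\|sY_j^{a-2}\|_w^\circ\cdot\|\theta(x)\|_w^\circ . \]
By Lemma~\ref{lem:model}, the maximum and $\|b\|_w^\circ$ can both be absorbed into a weight $M_w$ of integral $O(H_i)$. This is the required conclusion, with $e=3a-1$. \qed

\section{An auxiliary section}\label{sec:aux}

\begin{prop}\label{prop:aux}
Let $e\ge1$, and let $b\in H^0(A_{\Kb},L^{e+1})$ be a section that does not vanish identically on $D$. Let $B_w$ be a weight with integral at most $B$, where $B\ge0$. Let $T$ be a set of torsion points outside $D$ such that
\[ \|b(x)\|_w\le\exp(B_w)\,\|\theta(x)\|_w\qquad\text{for all $x\in T$ and all $w$.} \]
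Then $T$ lies on an effective divisor numerically equivalent to $nD$, with
\[ n\ll(h/m)^2\,(1+B/h). \]
Here and in the proof, constants may also depend on $e$.
\end{prop}
\begin{proof}
Let $j$ and $N$ be positive integers, with $N$ invertible in $k$ and $\nu=N^2\ge2(e+1)j$. Put
\[ V=H^0([N]^*L),\qquad V'=H^0([N]^*L\otimes L^{-(e+1)j}), \]
and let $r,r'$ be their dimensions. By Riemann--Roch, $r-r'\ll jr/\nu$. Consider
\[ U=\theta^{(e+1)j}V+b^jV\subseteq H^0([N]^*L\otimes L^{(e+1)j}), \]
with the norms
\[ \|u\|_{U,w}=\inf\Big\{\max\big(\|\theta^{ej}s_1\|_w,\ \exp(jB_w)\|s_2\|_w\big):u=\theta^{(e+1)j}s_1+b^js_2\Big\}. \]
For $x\in T$ we have $\|u(x)\|_w\le\|\theta(x)\|_w^j\,\|u\|_{U,w}$. By \eqref{eq:prod}, an element of negative height in $U$ therefore vanishes on $T$. By (D2), it is enough to arrange that $\deg U>0$.

Let $U_1=\theta^{(e+1)j}V$. The norm induced on $U_1$ is at most the supremum norm of $\theta^{ej}V$. Since $b$ and $\theta$ have no common component, multiplication by $b^j$ identifies $V/\theta^{(e+1)j}V'$ with $U/U_1$. This space has dimension $r-r'$. Its norm as a quotient of $U$ is at most $\exp(jB_w)$ times its norm as a quotient of $V$. By (D1),
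\[ \deg U\ge\deg(\theta^{ej}V)+\deg V-\deg(\theta^{(e+1)j}V')-jB(r-r'). \]
Applying Lemma~\ref{lem:szego} twice, we find
\[ \deg U\ge2\deg V-\deg V'-ejmr+(e+1)jmr'-jB(r-r')-O(j^2\delta r/\nu). \]
Now use Corollary~\ref{cor:slope} for $V$, the inequality \eqref{eq:degneg} for $V'$, and $m+\delta\ll h$. This gives
\[ \frac{\deg U}{r}\ge jm-c_1h-c_2\,\frac{j^2(h+B)}{\nu}. \]
Take $j=\lceil2c_1h/m\rceil$, and take the least permitted $N$ with $\nu>2c_2\,j(h+B)/m$. Then $\deg U>0$. The divisor obtained has $n=\nu+(e+1)j\ll h(h+B)/m^2$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{Reduction to minimal pairs}

Let $A$, $D$ and $S$ be as in the Main Theorem, and let $\pi\colon A\to A_0$ be the quotient by the stabilizer of $D$. Then $A_0$ is semistable, and $D=\pi^*D_0$ for a geometrically integral divisor $D_0$ with trivial stabilizer and $h^0(D_0)\le d$.

If the Mahler measure of $D_0$ were zero, then $D_0$ would have essential minimum zero by \eqref{eq:ess}. By Poincar\'e reducibility so would $D$, and $D$ would be special by Yamaki's theorem. Hence $(A_0,D_0)$ is admissible, of dimension at most $g$. Its dimension is one exactly when $D_{\Kb}$ is a translate of an abelian subvariety.

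The map $\pi$ extends to a flat map of abelian schemes over $C\setminus S$. So the closure of $D$ is the preimage of the closure of $D_0$, and $\pi$ maps $T(D,S)$ into $T(D_0,S)$. A divisor numerically equivalent to $nD_0$ pulls back to one numerically equivalent to $nD$. If $D$ is ample, then $\pi$ is an isogeny and the bad places are unchanged. We may therefore assume that $(A,D)$ is admissible.

If $p>0$, apply Proposition~\ref{prop:descent}. The field $K^{p^a}$ has the same genus and the same places as $K$, and $A_1$ has the same bad places as $A$. The isogeny $\pi\colon A_{1,K}\to A$ is bijective on prime-to-$p$ torsion and maps $D_1$ onto $D$. So $T(D,S)\subseteq\pi(T(D_1,S))$. Since $\pi_*D_1=D$, a divisor numerically equivalent to $nD_1$ pushes forward to one numerically equivalent to $nD$. It remains to prove the following.

\begin{thm}
Let $(A,D)$ be a minimal pair, let $S$ be a finite set of places containing the bad ones, and let $s_0$ be the number of good places in $S$. Then $T(D,S)$ lies on an effective divisor numerically equivalent to $nD$, with $n\ll\kappa\,(1+\gamma+s_0)$.
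\end{thm}
\begin{proof}
Take $c$, $e$, $b$ and $M_w$ from Theorem~\ref{thm:prox}, and let $x\in T(D,S)$. If $w$ does not lie above $S$, then $x$ reduces to a point outside the closure of $D$. This means that $\|\theta(x)\|_w^\circ=1$, so that
\[ \|b(x)\|_w^\circ\le\exp(M_w)\,\|\theta(x)\|_w^\circ . \]
Above $S$, the same inequality holds with $c+M_w$ in place of $M_w$. Thus Proposition~\ref{prop:aux} applies to $T(D,S)$, with
\[ B_w=e\log\|\theta\|_w+M_w+c\cdot\mathbf{1}_{w\mid S}. \]
There are $O(h)$ bad places, so we may take $B\ll1+\gamma+h+s_0$. Since $h\gg1$, we get
\[ n\ll(h/m)^2\,(1+\gamma+s_0). \]
Finally, $(h/m)^2\ll\kappa$ by Theorem~\ref{thm:gap} and Proposition~\ref{prop:ell}.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}

\begin{example}
Let $A/K$ be any semistable elliptic curve, and let $D=\{P\}$ with $P\in A(K)$ of positive height. For $N$ invertible in $k$, \eqref{eq:prod} gives
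\[ \int\sum_{x\in A[N]}-\log\|\theta(x)\|_w^\circ\,dw=N^2h . \]
The integrand is nonnegative. Above a good place where some point of $A[N]$ meets $P$, it is at least $1$. So $A[N]\subseteq T(D,S)$ for a set $S$ containing at most $N^2h$ good places, and a divisor containing $A[N]$ has $n\ge N^2$. Hence linear growth in $\#S$ is attained for every such pair. Products with a constant abelian variety give examples in all dimensions.
\end{example}

\begin{example}
Linear growth is also attained for ample divisors in any dimension $g\ge2$. Let $k=\overline{\mathbb{F}}_p$, and let $A/k$ have $p$-rank zero, so that $A'_\tor=A(k)$. Let $(D_v)_{v\in\mathbb{P}^1}$ be a general pencil of very ample divisors, and let $D$ be its generic member over $K=k(t)$. Its Mahler measure is $1$, so $D$ is not special. A point of $D_v(k)$ outside the base locus meets the closure of $D$ only above $v$. If the $D_v$ with $v\in S$ are reduced, then every divisor containing $T(D,S)$ contains $\sum_{v\in S}D_v$, and so $n\ge\#S$.
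\end{example}

\end{document}
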